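\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\MSL}{\check{\mathcal{M}}}
\newcommand{\MPGL}{\hat{\mathcal{M}}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\KU}{\mathsf{KU}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Th}{Th}
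\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\pull}{pull}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}[definition]{Remark}
\newtheorem{situation}[definition]{Situation}
\newtheorem{construction}[definition]{Construction}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}

\begin{document}

\title{Stable homotopy types of moduli spaces of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d$ and $e$ be prime to $n$. We show that, after inverting $n$, the suspension spectrum of the moduli space of $\SL_n$-Higgs bundles of degree $d$ is equivalent to a stringy Thom spectrum attached to the orbifold of $\PGL_n$-Higgs bundles of degree $e$ and its gerbe. Mirror symmetry, known for rational cohomology and for complex $K$-theory, therefore holds in every cohomology theory in which $n$ is invertible, and it respects all stable operations. It follows that the stable homotopy types of these moduli spaces are independent of the degree, away from $n$.
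\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective complex curve of genus $g\geq 2$, let $x\in X$, and let $d,e$ be integers prime to $n\geq 2$. We write $\MSL_d$ for the moduli space of stable trace-free Higgs bundles of rank $n$ with a fixed determinant of degree $d$. The group $\Gamma=\Jac(X)[n]$ acts on it, and
$$\MPGL_e=[\MSL_e/\Gamma]$$
is the orbifold of $\PGL_n$-Higgs bundles of degree $e$. The endomorphisms of the fibre at $x$ form an Azumaya algebra $\Aa$ on $\MPGL_e$. The gerbe $\alpha$ of Hausel--Thaddeus \cite{HT} is a power of its class; the exponent is prime to $n$ and will play no role. All spaces carry the analytic topology.

Groechenig and Shen \cite[Theorem 1.1(a)]{GS} express mirror symmetry for this pair as an equivalence
\begin{equation}\label{eqn:GS}
\KU(\MSL_d)\simeq \KU(\MPGL_e,\alpha).
\end{equation}
The purpose of this article is to replace $\KU$ by the sphere spectrum. We first have to say what takes the place of the right-hand side.

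Let $c\subset \Gamma$ be a cyclic subgroup of order $m$. Over the fixpoint locus $\MSL_e^c$, the invariant subalgebra $\Aa^c$ is fibrewise a product of $m$ matrix algebras. The spectrum of its centre is a torsor $C_c\to \MSL_e^c$ under the dual group $c^*$, as in \cite[Section 6]{GS}. It carries the $(\Gamma\times c^*)$-equivariant vector bundle
$$\Ff_c=(\Aa/\Aa^c)^{\oplus (g-1)}.$$
Stably, this is one half of the normal bundle of the fixpoint locus, and its rank $F_c=(g-1)n^2(1-1/m)$ is the fermionic shift. For a cyclic group of order dividing $n$, we denote by $\varepsilon$ the idempotent of its group ring over $\Zb[1/n]$ which projects to the faithful characters.

\begin{definition}\label{def:stringy}
The \emph{stringy spectrum} of $(\MPGL_e,\alpha)$ is
$$\Sigma^{\st}(\MPGL_e,\alpha)=\bigvee_{c\subset\Gamma\text{ cyclic}}\varepsilon\,\Th(C_c,\Ff_c)_{h\Gamma}[1/n],$$
where $\Th$ denotes the Thom spectrum and $\varepsilon$ acts through $c^*$. For a spectrum $E$ we write $E^*_{\st}(\MPGL_e,\alpha)$ for its $E$-cohomology.
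\end{definition}

For $E=H\Cb$ this is the stringy cohomology of \cite[Section 4]{HT}, with the sectors grouped according to the subgroup they generate. For $E=\KU[1/n]$ it is the twisted $K$-theory in \eqref{eqn:GS}, with $n$ inverted (Remark \ref{rmk:KU}). We prove the following.

\begin{theorem}\label{main}
\begin{itemize}
\item[(a)] There is an equivalence of spectra $\Sigma^\infty_+\MSL_d[1/n]\simeq \Sigma^{\st}(\MPGL_e,\alpha)$.
\item[(b)] For every spectrum $E$ on which $n$ is invertible there is an isomorphism $E^*(\MSL_d)\simeq E^*_{\st}(\MPGL_e,\alpha)$. These isomorphisms commute with all stable cohomology operations.
\item[(c)] After inverting $n$, the stable homotopy types of $\MSL_d$, of $\MPGL_d$, and of the moduli space of stable $\GL_n$-Higgs bundles of degree $d$ do not depend on $d$.
\end{itemize}
\end{theorem}

Part (b) covers real $K$-theory, cobordism and stable cohomotopy, and it gives an isomorphism of modules over the Steenrod algebra at every prime $p\nmid n$. It also shows that, away from $n$, an isomorphism as in \eqref{eqn:GS} can be chosen to commute with Adams operations. On the twisted sectors these operations are corrected by the cannibalistic class of $\Ff_c$. The analogous correction by the age bundle of \cite{JKK} appears in the work of Edidin--Jarvis--Kimura \cite{EJK}.

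\begin{rmk}
The set of inverted primes is optimal. The summand $c=1$ is $\Sigma^\infty_+\MPGL_e$, and $H_1(\MPGL_e,\Zb)=\Gamma$, whereas $\MSL_d$ is simply connected. So this summand is not a retract of $\Sigma^\infty_+\MSL_d$ at any prime dividing $n$. Accordingly, Theorem \ref{main} says nothing about \eqref{eqn:GS} at those primes. Our map is not a Fourier--Mukai transform.
\end{rmk}

Rationally, Theorem \ref{main}(a) is an equality of Betti numbers. This is part of the Hausel--Thaddeus conjecture, proved by Groechenig--Wyss--Ziegler \cite{GWZ}. Maulik and Shen \cite{MS} realised it by an endoscopic isomorphism, which has since been lifted to motives with coefficients of characteristic zero \cite{HPL} and made compatible with mapping class groups \cite{La}. P\u{a}durariu and Toda \cite{PT} extended \eqref{eqn:GS} to quasi-BPS categories, and Toda \cite{To} has established a categorical correspondence beyond the elliptic locus. These results concern invariants which are rational or linear over $\KU$, and do not determine the stable attaching maps of $\MSL_d$.

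Part (c) should be compared with a theorem of Shen and Zhang \cite{SZ}: in genus $2$, the $\GL_5$ moduli spaces of degrees $1$ and $2$ are not homotopy equivalent. Galois conjugation relates different degrees only after profinite completion.

\subsubsection*{Methods}
We work with character varieties instead of the Hitchin fibration. Cut $X$ along a curve $b$ which is dual to $c$. The local systems which have an invariant flag on the cut surface, in cyclic relative position across $b$, form a space $Z$ that retracts onto a character variety of an $m$-fold cover of $X$. The proof has three steps.
\begin{itemize}
\item Regluing along arcs shows that the other relative positions do not contribute (Section \ref{sec:arcs}).
\item Since $Z$ is not proper over the moduli space, it does not define a map directly. We obtain a map of spectra by inverting a Hecke operator on a space of logarithms of the boundary monodromy (Section \ref{sec:hecke}). A Springer argument with full flags would require inverting $n!$; this step allows us to invert only $n$.
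\item We determine the image of the map by moving the puncture around the surface (Section \ref{sec:map}).
\end{itemize}
We rely on the equality of Betti numbers \cite{GWZ,MS}, on Markman's generators \cite{Ma}, and on results from \cite[Section 6]{GS}, which are recalled in Section \ref{sec:torsion}.

Several ideas are borrowed. Bruhat stratifications of character varieties, auxiliary punctures and monodromy in the eigenvalues come from Mellit \cite{Me}. The flag correspondences of \S\ref{ssec:gysin} are used rationally in \cite{HMMS} and, together with a moving puncture, in \cite{OA}. The reduction to a Levi subgroup is modelled on Bonnaf\'e--Rouquier \cite{BR} and Lusztig--Yun \cite{LY}. Our use of logarithms and of the affine Coxeter complex is inspired by Simpson's filtered local systems \cite{Si1} and by Li--Nadler \cite{LN}.

\section{Preliminaries}

We write $\ex(\lambda)=\exp(2\pi i\lambda)$, $\zeta_d=\ex(d/n)$ and $\Tb=\Hom(H_1(X),\Cb^\times)$, and we identify $\Gamma$ with $\Tb[n]$.

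\begin{situation}\label{sit}
We fix a cyclic subgroup $c\subset\Gamma$ of order $m$, and put $r=n/m$, $\omega=\ex(1/m)$ and $R=\Zb[1/n,\omega]$. We choose a non-separating oriented simple closed curve $b\subset X\setminus x$ such that $c$ is generated by $\delta\mapsto\omega^{|\delta|}$. Here $|\delta|$ is the intersection number with $b$; its sign is fixed in the proof of Lemma \ref{lemma:reglue}. Let $\pi\colon\widetilde X\to X$ be the corresponding cyclic cover. The annihilator of $c$ under the Weil pairing is $c^\perp=\{\gamma\in\Gamma:\gamma(b)^r=1\}$.
\end{situation}

\subsection{Sheaves of spectra}

Let $p\colon\Cb^\times\to\Cb^\times$ be the $m$-th power map and let $\mathbb K=\varepsilon\, p_*\Sb[1/n]$. The homology of $\mathbb K$ is a rank one local system $\kappa$ of $R$-modules.

Every space $Y$ below is locally compact, Hausdorff and finite-dimensional, and parametrises local systems $V$ with additional structure. We pull back $\mathbb K$ and $\kappa$ along the determinant $\det V(b)$ of the holonomy along $b$. Likewise $p$ gives a cover $\widetilde Y=\{\beta^m=\det V(b)\}$. For an oriented virtual real vector bundle $\xi$ we set
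$$\sS(Y;\xi)=\Gamma_{\rm cpt}(Y,\mathbb K\wedge\Sb^\xi),\qquad H(Y)=H^*_{\rm cpt}(Y,\kappa).$$
We use the following consequences of the six-functor formalism for sheaves of spectra \cite{Vo}.
\begin{itemize}
\item[(S1)] There are pullbacks along proper maps and extensions by zero along open embeddings. A closed subset and its complement give a cofibre sequence.
\item[(S2)] A section of a vector bundle $\eta$ with zero locus $Y_0$ gives a \emph{Thom map} $\sS(Y_0;\xi)\to\sS(Y;\xi+\eta)$. No transversality is needed.
\item[(S3)] A smooth fibre bundle $Y'\to Y$ gives a map $\sS(Y';\xi+T_{Y'/Y})\to\sS(Y;\xi)$.
\item[(S4)] If $Y$ is a manifold, then $\sS(Y;TY+\xi)\simeq\varepsilon\Th(\widetilde Y,\xi)[1/n]$ (Atiyah duality).
\item[(S5)] The spectrum $\sS(Y;\xi)$ is bounded below and its homology is $H(Y)$, up to regrading. Equivalences can therefore be detected on $H$.
\end{itemize}
The maps (S1)--(S3) come from maps of sheaves and are compatible with base change.

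\subsection{Character varieties}

Let $S$ be the complement in $X$ of a small open disc around $x$, let $\partial$ be its boundary, and let $y\notin b$ be an interior point. Let $\nu=(\nu_1,\dots,\nu_k)$ be a composition of $n$. We denote by $M^\nu$ the stack of rank $n$ local systems $V$ on $S$ with a flag $F$ of type $\nu$ in $V|_\partial$. The monodromy along $\partial$ is called $h$, and $h_j$ is its action on $\gr_j=F_j/F_{j-1}$. Three compositions have names:
$$\sG=(n),\qquad \sP=(r,\dots,r),\qquad \sB=(1,\dots,1).$$

For $u\in\Cb^\times$ there is a variant $M^\nu_{*,u}$. Here $V$ is defined on $S\setminus y$ and has an invariant line $\ell$ near $y$. The monodromy $J$ at $y$ acts on $\ell$ by $u^{1-n}$ and on $V/\ell$ by the scalar $u$. In both cases $\det h=1$, so that $\det V\in\Tb$.

For a substack $Y$ of $M^\nu$ or $M^\nu_{*,u}$ and a refinement $\nu'$ of $\nu$, we write $Y^{\nu'}$ for its preimage in the stack with finer flags. A subscript $z=(z_j)$ imposes that $h_j$ is the scalar $z_j$. We obtain $M^\nu_z$ and $M^\nu_{z,u}$ in this way.

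Eigenvalues are \emph{generic} if one cannot select the same number of them at each puncture, neither none nor all, with total product $1$. In that case $V$ is irreducible. We then discard the scalar automorphisms and regard $M^\nu_z$ and $M^\nu_{z,u}$ as complex manifolds. The parameters $\zeta_d$ and $(\zeta_d,1)$ are generic. So is every choice with $|u|\neq1$ in which the eigenvalues of $h$ have modulus one.

Put $M_d=M^{\sG}_{\zeta_d}$. Non-abelian Hodge theory identifies it with the $\GL_n$-Higgs moduli space. It also identifies the fibre of $\det\colon M_d\to\Tb$ over $1$ with $\MSL_d$, compatibly with $\Gamma$ and $\Aa$ \cite{HT,HT2}.

\begin{proposition}\label{prop:trivial}
Fix a punctured compact Riemann surface and a type of flag at each puncture. Consider local systems with flags, such that the local monodromies act by scalars on the graded pieces.
\begin{itemize}
\item[(a)] Their moduli spaces form a topologically locally trivial fibration over the set of generic scalars.
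\item[(b)] If one of the flags is full, the local systems formed by the compactly supported cohomology of the fibres extend across the non-generic locus. This remains true with coefficients pulled back along the determinant of a holonomy.
\end{itemize}
\end{proposition}
\begin{proof}
We recall the standard argument. Given scalars $z_0$ with total determinant one, choose $\lambda_0$ with $\ex(\lambda_0)=z_0$ and real parts in $[0,1)$. Let $D\in\Zb$ be the sum of its entries, with multiplicities. If $z_0$ is generic or a flag is full, then $D$ and the multiplicities have no common divisor. So there are parabolic weights for which semistability implies stability.

Let $\mathcal H$ be the moduli space of stable parabolic logarithmic $\hbar$-connections of degree $D$ whose residues act on the graded pieces by scalars $-\lambda$ \cite{Al}. It has a map $f$ to the vector space $\mathbb A=\{(\hbar,\lambda):\sum\lambda=\hbar D\}$. This map is smooth, since by stability the only obstruction is the trace. It is equivariant for the scaling action of $\Cb^\times$. Limits at $0$ exist by Langton's argument (see \cite{Si3,Ro}), and the fixpoint locus is compact because the parabolic Hitchin map is proper \cite{Yo}. Thus $\mathcal H$ is semiprojective. Its core $K$ is compact, and $\Rb_{>0}$ acts freely and properly on $(\mathcal H\times[0,\infty))\setminus(K\times0)$ with compact quotient \cite{Si2,HRV}. Hence
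$$\{(w,s,v)\in\mathcal H\times[0,\infty)\times\mathbb A:\ f(w)=sv,\ (w,s)\notin K\times0\}/\Rb_{>0}$$
is a manifold with boundary whose interior is $\mathcal H$. Its projection to $\mathbb A$ is a proper submersion, also on the boundary. By Ehresmann's theorem $f$ is a trivial fibration.

Near $(1,\lambda_0)$, no two residual eigenvalues at the same puncture differ by a non-zero integer. The Riemann--Hilbert correspondence therefore identifies $f$ with the family of character varieties wherever $\ex(\lambda)$ is generic. Both assertions follow.
\end{proof}

By (S5), \emph{parallel transport} along a path of generic parameters is an equivalence of spectra: restriction from the family over the interval to either end is an equivalence.

\subsection{Adding flags}\label{ssec:gysin}

Let $\zeta$ be a scalar and let $\nu'$ refine $\nu$. Let $\uu_{\nu\nu'}$ be the bundle of endomorphisms of the $\gr_j$ which strictly lower the finer flag. On $Y^{\nu'}_\zeta$ it has the section $\frac1{2\pi i}\log(h_j/\zeta)$, whose zero locus is the flag bundle of $Y_\zeta$. Pullback to this flag bundle, followed by the Thom map, defines
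$$\iota_{\nu\nu'}\colon\sS(Y_\zeta;\xi)\to\sS(Y^{\nu'}_\zeta;\xi+\uu_{\nu\nu'}).$$
As a real bundle, $\uu_{\nu\nu'}$ is the vertical tangent bundle of the flag bundle. Restriction and (S3) thus give a map $\rho_{\nu\nu'}$ in the opposite direction. On $H$, the composite $\rho_{\nu\nu'}\iota_{\nu\nu'}$ is the Euler characteristic of the flag variety, up to sign.

In the same way, the section $J-1$ of $\Hom(V/\ell,\ell)$ cuts out a $\mathbb P^{n-1}$-bundle over $M^\nu_z$ inside $M^\nu_{z,1}$. We obtain maps $\iota_y$ and $\rho_y$ with
\begin{equation}\label{eqn:retract}
\rho_y\iota_y=\pm n\quad\text{on }H.
\end{equation}
They are also defined for the loci cut out by relative positions in the next section. On $H$, the maps at $y$ commute with those at $\partial$, and all of them commute with (S1) and with parallel transport.

\section{Regluing local systems along arcs}\label{sec:arcs}

\subsection{A vanishing lemma}

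An \emph{arc} is an embedded oriented arc in $S\setminus y$ with both endpoints on $\partial$. An \emph{arc system} $\Dd$ is a finite set of disjoint arcs. Transporting $F$ from the start and from the end of an arc $\delta$ gives two flags $F^-$, $F^+$ in the same vector space. Their relative position is the matrix
$$n_{ij}(\delta)=\dim\gr^{F^-}_i\gr^{F^+}_j.$$
A \emph{$\Dd$-stratum} of $M^\nu$ or $M^\nu_{*,u}$ is a locus on which these matrices are fixed for all $\delta\in\Dd$.

A module $E$ over $R[\tau^{\pm}]=R[\tau_1^{\pm1},\dots,\tau_k^{\pm1}]$ defines a local system, by pullback along $(\det h_j)_j$. The free module corresponds to the cover on which logarithms $\lambda_j$ with $\ex(\lambda_j)=\det h_j$ are chosen, and $\tau_j$ raises $\lambda_j$ by one. For $\varrho\in\Rb_{>0}^k$, let $Y(\varrho)\subset Y$ be the locus where all eigenvalues of $h_j$ have modulus $\varrho_j$.

For a principal bundle with connected structure group, compactly supported cohomology with coefficients from the base vanishes on the total space if and only if it vanishes on the base. This is seen from the top corner of the Leray spectral sequence. Vanishing on a stack of local systems will therefore mean vanishing on any space of framed objects.

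\begin{lemma}\label{lemma:reglue}
Let $Y$ be a $\Dd$-stratum on which $n_{ij}(\delta)>0$ for some $\delta\in\Dd$. If $\tau_j-\omega^{|\delta|}\tau_i$ is invertible on $E$, then $H^*_{\rm cpt}(Y(\varrho),\kappa\otimes E)=0$.
\end{lemma}
\begin{proof}
Consider first the larger locus $Y'\subset Y$ where $|\det h_l|=\varrho_l^{\nu_l}$ for all $l$. Frame $V$ along $\delta$ by a basis adapted to both $F^-$ and $F^+$. The structure group is an intersection of two parabolic subgroups, so it is connected. Pick a basis vector of bidegree $(i,j)$. For $w\in S^1$, cut $V$ along $\delta$ and reglue it by the automorphism which multiplies this vector by $w$.

This automorphism preserves $F^\pm$, so the flag along $\partial$ reglues as well. The other arcs are disjoint from $\delta$, so their relative positions do not change. The boundary crosses $\delta$ in opposite directions at its two ends. With suitable conventions, $\det h_i$ is therefore multiplied by $w^{-1}$ and $\det h_j$ by $w$. We fix the sign of the intersection number so that $\det V(b)$ is multiplied by $w^{-|\delta|}$; this choice does not depend on $\delta$.

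We have obtained a circle action on the framed version of $Y'$. The monodromy of $\kappa\otimes E$ along its orbits is $\tau_j\tau_i^{-1}\omega^{-|\delta|}$. By proper homotopy invariance this element acts trivially on cohomology, which must therefore vanish.

Now argue by descending induction on the number of parts of $\nu$. On $Y'\setminus Y(\varrho)$, ordering the eigenvalues of each $h_l$ by modulus refines $F$ strictly. Stratify by the type of the finer flag and then by its relative positions. Each piece maps to the space of moduli $\varrho'$, with fibres of the form $Y''(\varrho')$ for a $\Dd$-stratum $Y''$ of the finer type. On $Y''$ we have $n_{i'j'}(\delta)>0$ for some parts $i'$ of $i$ and $j'$ of $j$, and $\tau_{i'},\tau_{j'}$ act on $E$ as $\tau_i,\tau_j$. So the fibres have no cohomology by induction. The assertion for $Y(\varrho)$ follows from that for $Y'$.
\end{proof}

\subsection{The cyclic stratum}

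\begin{definition}
For $\nu=\sP$, let $Z_\Dd$ be the $\Dd$-stratum on which $n_{ij}(\delta)=0$ unless $j\equiv i+|\delta|\pmod m$. It is open in the closed locus $\overline Z_\Dd$ where the relative positions are at most these in the Bruhat order.
\end{definition}

The \emph{standard system} consists of arcs $a=a_1,b_1,\dots,a_g,b_g$ giving the usual generators of $\pi_1(S)$. We choose it so that $b$ is parallel to $b_1$ and meets only $a$, with $|a|=1$. When $y$ is present we add an arc cutting off a disc around $y$. We write $Z\subset\overline Z$ for the loci attached to this system.

Label the boundary circles of $\pi^{-1}(S)$ so that $a$ lifts to arcs from $\partial_i$ to $\partial_{i+1}$. A refinement $\nu$ of $\sP$ and scalars $z$ prescribe a flag type and eigenvalues on each $\partial_i$. Let $N^\nu_z$ be the corresponding moduli space of rank $r$ local systems $\widetilde V$ on $\pi^{-1}(S)$. The direct image, with $F_i=\bigoplus_{j\leq i}\widetilde V|_{\partial_j}$, embeds $N^\nu_z$ in $(Z_\Dd)^\nu_z$ for every $\Dd$. We put $N_e=N^{\sP}_{\zeta_e}$. Tensoring with a rank one local system identifies $N_e$ with the character variety of $\widetilde X$ of rank $r$ and degree $e$.

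\begin{lemma}\label{lemma:Z}
Let $\nu$ refine $\sP$, let $\uu=\uu_{\sG\sP}$, and assume that the parameters are generic.
\begin{itemize}
\item[(a)] The inclusion $N^\nu_z\subset Z^\nu_z$ is a homotopy equivalence of manifolds, with stable normal bundle $(2g-1)\uu$. The cover $\widetilde Z^\nu_z\to Z^\nu_z$ is trivial.
\item[(b)] The groups $H(Z^\nu_z)$ and $H(Z^\nu_{z,u})$ form local systems. For $\nu=\sB$ and complex coefficients, their composition factors extend across the non-generic locus.
\end{itemize}
\end{lemma}
\begin{proof}
Let $P=LU\subset\GL_n$ be the parabolic subgroup of type $\sP$. In terms of holonomy matrices,
$$h=[A_1,B_1]\cdots[A_g,B_g]\,J,$$
with $J=1$ if $y$ is absent. The stratum $Z$ is given by the conditions that $A_1\in PwP$, for a cyclic block permutation $w$, and that $h$ and all other matrices lie in $P$. Conjugate so that $A_1\in wP$. The remaining gauge group is $Q=P\cap wPw^{-1}=LU'$. Replace $B_1$ by the variable $B'=A_1B_1A_1^{-1}$. The conditions $B_1,h\in P$ then become $B'\in Q$. So $Z$ is the quotient by $Q$ of the space of
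$$(A_1,B',A_2,\dots,B_g)\in wP\times Q\times P^{2g-2},$$
together with $(J,\ell)$ if $y$ is present. The Levi parts of these matrices describe a rank $r$ local system $\widetilde V$ on the cover. The finer flag and the scalars $z$ only involve $\widetilde V$.

If $y$ is absent, the quotient by $L$ is therefore the vector bundle $(2g-1)\uu\oplus\uu'$ over $N^\nu_z$, and it maps to $Z^\nu_z$ with fibre $U'$. This gives the first part of (a). Taking determinants of the diagonal blocks in the relation shows that, for a lift $\tilde b$ of $b$,
\begin{equation}\label{eqn:det}
\det V(b)=(\det\widetilde V(\tilde b))^m\cdot(\text{a monomial in the parameters}).
\end{equation}
This trivialises the cover on each fibre, and shows that $\kappa$ comes from the parameter space.

If $y$ is present, stratify by the least $i$ with $\ell\subset F_i$. Write $J=u+v\otimes f$ with $0\neq v\in\ell$. Then $J\in P$ if and only if $f(F_{i-1})=0$. Passing from $(J,\ell)$ to the induced data on $\gr_i$ is a vector bundle of rank $n-r$. Each stratum is thus related, by bundles with affine fibres, to a family of character varieties of $\widetilde X$, and \eqref{eqn:det} holds on it. Its eigenvalues are generic, since a selection on $\widetilde X$ is also one on $X$. Now (b) follows from Proposition \ref{prop:trivial}.
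\end{proof}

\section{Logarithms and Hecke operators}\label{sec:hecke}

\begin{situation}
Throughout this section we fix a real number $u>1$, work inside $M^\nu_{*,u}$, and omit the subscript $*,u$. Let $\Uu^\nu$ be the complex manifold of points with $V$ irreducible. It contains the locus $\Omega$ where all eigenvalues of $h$ have modulus one.
\end{situation}

The boundary monodromy is a submersion to $\SL_n$ at irreducible representations. Hence $(h_j)_j$ is a submersion from the framed version of $\Uu^\nu$ to the determinant one subgroup of $\prod_j\GL_{\nu_j}$.

\subsection{Lattices}

\begin{definition}
Let $h$ be an automorphism of a vector space $W$, with generalised eigenspaces $W_z$. A \emph{lattice} for $h$ is a family of $h$-stable subspaces $\Lambda_\lambda\subset W_{\ex(\lambda)}$, $\lambda\in\Cb$, with $\Lambda_{\lambda-1}\subset\Lambda_\lambda$. We require $\Lambda_\lambda=0$ for $\operatorname{Re}\lambda\ll0$ and $\Lambda_\lambda=W_{\ex(\lambda)}$ for $\operatorname{Re}\lambda\gg0$. Its \emph{residue} $\Xi$ is the endomorphism of $\bigoplus_\lambda\Lambda_\lambda/\Lambda_{\lambda-1}$ which satisfies $\ex(\Xi)=h$ and has eigenvalue $\lambda$ on the summand of index $\lambda$.
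\end{definition}

Lattices correspond to logarithmic extensions of a regular singular connection. For $h$ near $h_0$, group the indices $\lambda$ into clusters around the logarithms of the eigenvalues of $h_0$. A lattice is then a $\Zb$-indexed invariant flag in each spectral cluster of $h$. This description defines a topology on the set of pairs $(h,\Lambda)$, for which $\Xi$ is a continuous endomorphism of a vector bundle.

Let $\Ll^\nu\to\Uu^\nu$ be the space of choices of a lattice for each $h_j$. For a locally closed $Y\subset M^\nu$, let $\Ll Y$ be the preimage of $Y\cap\Omega$. It is the disjoint union of the subspaces $\Ll_dY$, $d\in\Zb$, on which the total trace of the residues is $d$.

\begin{construction}\label{con:hecke}
Consider pairs of points of $\Ll^\nu$ which differ only in the $j$-th lattice, with $\Lambda_{\lambda-1}\subset\Lambda'_\lambda\subset\Lambda_\lambda$ and $\sum_\lambda\dim\Lambda_\lambda/\Lambda'_\lambda=k$. Over either factor, the space of such pairs is the space of $\Xi$-stable subspaces in a Grassmann bundle. It is thus the zero locus of the vertical vector field defined by $\Xi$. Pull back from the first factor by (S1), and push forward to the second by (S2) and (S3); the latter is Dold's transfer \cite{Do}. We obtain an endomorphism $\sT_{j,k}$ of the direct image with compact supports of $\Sb$ along $\Ll^\nu\to\Uu^\nu$. It induces maps
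$$\sT_{j,k}\colon\sS(\Ll_dY;\xi)\to\sS(\Ll_{d+k}Y;\xi)$$
for every $Y$ and every $\xi$ pulled back from $\Uu^\nu$.
\end{construction}

We compute these operators on homology by Springer theory. Let $W_\nu=\prod_jS_{\nu_j}$ and $\widetilde W_\nu=W_\nu\ltimes\Zb^n$. Write $R[\Zb^n]=R[q_1^{\pm1},\dots,q_n^{\pm1}]$, and let $\Rr_\nu$ be the subring of $W_\nu$-invariants. It is central in $R[\widetilde W_\nu]$.

Where the $h_j$ are regular semisimple, the orderings of their eigenvalues together with logarithms form a $\widetilde W_\nu$-torsor. An $R[\widetilde W_\nu]$-module $E$ thus gives a local system. Let $\IC(E)$ be its intermediate extension to $\Uu^\nu$, for the stratification by Jordan type. The definition by gluing \cite[1.4, 2.1]{BBD} requires no finiteness of the rank. Morphisms between such sheaves are determined by their restrictions to the open stratum.

Let $\nu'$ refine $\nu$. By the description in terms of clusters, $f\colon\Ll^{\nu'}\to\Uu^\nu$ is locally on the base a disjoint union of pullbacks of partial Grothendieck--Springer maps along submersions. These are small and have smooth source. Hence
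\begin{equation}\label{eqn:IC}
Rf_!R=\IC(R[\widetilde W_\nu/W_{\nu'}]).
\end{equation}
Checking on the regular semisimple locus, we obtain the following, naturally in $Y\subset M^\nu$.
\begin{itemize}
\item The group $H(\Ll Y^{\nu'})$ is an $\Rr_{\nu'}$-module. The operator $\sT_{j,k}$ acts as the $k$-th elementary symmetric function in the variables of the $j$-th part.
\item There are $\Rr_\nu$-linear maps $\pull\colon H(\Ll Y)\to H(\Ll Y^{\nu'})$ and $\tr$ in the opposite direction, with
\begin{equation}\label{eqn:trace}
\tr\circ f\circ\pull=\sum_{w\in W_\nu/W_{\nu'}}wf\qquad(f\in\Rr_{\nu'}).
\end{equation}
\end{itemize}

\subsection{Comparison with scalar monodromy}

Choose Hermitian metrics (up to scale) on the $\gr_j$. Let $\hh_\nu$ be the bundle of tuples of Hermitian endomorphisms of the $\gr_j$ with total trace zero. Near the locus $h_j=\zeta_d$ in $\Ll_dY$ we have $\Xi=d/n+\Xi_0$, where $\Xi_0=\frac1{2\pi i}\log(h_j/\zeta_d)$ has small real eigenvalues. The Hermitian part of $\Xi_0$ is a section of $\hh_\nu$, and it vanishes only if $\Xi_0=0$. The Thom map and extension by zero give
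\begin{equation}\label{eqn:real}
\sS(Y_{\zeta_d,u};\xi)\to\sS(\Ll_dY;\xi+\hh_\nu).
\end{equation}

\begin{proposition}\label{prop:real}
For $Y=M^\nu$ and $Y=Z^\nu$, the map \eqref{eqn:real} is an equivalence. On homology these equivalences identify $\iota_{\nu\nu'}$ with $\pull$.
\end{proposition}
\begin{proof}
Where $\Xi_0$ is small, $\pull$ is the pullback along the map which forgets the finer flag, because this is so on the regular semisimple locus. The metric gives $\hh_\nu=\hh_{\nu'}\oplus\uu_{\nu\nu'}$, and the Hermitian part of $\Xi_0$ splits accordingly. The second assertion follows from the multiplicativity of Thom classes.

For the first, identify a point $\Phi\in\hh_\nu$ with the increasing real filtrations of the $\gr_j$ given by its eigenspaces. Let $\Kk\subset\hh_\nu|_{Y\cap\Omega}\times[0,1]$ consist of the pairs $(\Phi,v)$ such that $h$ preserves $\Phi$ and has the single eigenvalue $\zeta_d\ex(v\lambda)$ on $\gr^\Phi_\lambda$. The formula
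$$\Phi_{\leq\lambda}=\bigoplus_{\lambda-1<\lambda'\leq\lambda}\Lambda_{\lambda'+d/n}$$
identifies $\Ll_dY$ with the fibre $\Kk_1$. This is a homeomorphism: on both sides, convergence means convergence in $Y$, of the jumps, and of the $\Phi_{\leq\lambda}$ for $\lambda$ not a jump of the limit.

Where $\Phi$ is small, consider the section $\frac12(\Xi_0+\Xi_0^*)+(1-v)\Phi$ on $\Kk$. In an orthonormal basis adapted to $\Phi$ in which $\Xi_0$ is triangular, its diagonal consists of the jumps of $\Phi$. It thus vanishes exactly on $Y_{\zeta_d,u}\times[0,1]$. Its Thom map restricts to \eqref{eqn:real} on $\Kk_1$. On the closed subset $\Kk_{00}\subset\Kk_0$ where all $h_j=\zeta_d$, which is the total space of $\hh_\nu$, it restricts to an equivalence. It remains to show that the restrictions
$$H(\Kk_1)\leftarrow H(\Kk)\to H(\Kk_0)\to H(\Kk_{00})$$
are isomorphisms.

\emph{Step 1.} For the first two maps we show that the part of $\Kk$ over a half-open interval $I$ has no cohomology. We may fix the jumps of $\Phi$. Then $\Phi$ is a flag of some type $\nu'$, and $h$ acts on the graded pieces by generic scalars $z(v)$ times a unipotent element. Stratify by the conjugacy class $O$ of this element, and argue by induction on $O$. The closure $\overline O$ is resolved by the cotangent bundle of a partial flag variety. The pullback of this resolution is a family $Y^{\nu''}_{z(v),u}$, $v\in I$. It has no cohomology, by Proposition \ref{prop:trivial} or Lemma \ref{lemma:Z}(b), since $I$ is half-open. Centralisers in general linear groups are connected, so the cohomology sheaves of the resolution are constant along the smaller classes. These contribute nothing by induction, and hence neither does $O$.

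\emph{Step 2.} For the last map we show that the space of filtrations fixed by a unipotent element $\neq1$ has no compactly supported cohomology. This is the Solomon--Tits argument. Choose a Borel subgroup containing the element. The space of all filtrations is stratified, equivariantly for this subgroup, by the products $C_w\times\Lambda_w$, $w\in W_\nu$. Here $C_w$ is the Schubert cell, and $\Lambda_w$ is the cone of ordered jumps which are strictly ordered at the descents of $w$. Unless $w$ is the longest element, $\Lambda_w$ has a factor $[0,\infty)$ and contributes nothing. The open cell contains no fixed point.
\end{proof}

\subsection{Supports}

\begin{proposition}\label{prop:support}
Let $Y\subset M^\nu$ be a locally closed union of $\Dd$-strata and let $\nu'$ refine $\nu$. Every point in the support of the $\Rr_\nu$-module $H(\Ll Y^{\nu'})$ is the image of a point $(q_1,\dots,q_n)$, with values in a field over $R$, which has the following property. It is constant on the parts of a refinement $\nu''$ of $\nu$, with values $\tau_j$, and for every reordering of these parts within the parts of $\nu$ there is a point of $Y^{\nu''}\cap\Omega$ at which
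\begin{equation}\label{eqn:star}
n_{ij}(\delta)>0\ \Longrightarrow\ \tau_j=\omega^{|\delta|}\tau_i\qquad(\delta\in\Dd).
\end{equation}
\end{proposition}
\begin{proof}
Put $\mathbf H(E)=H^*_{\rm cpt}(Y\cap\Omega,\kappa\otimes\IC(E))$. Locally on $\Uu^\nu$, a branch of the logarithm reduces the $\widetilde W_\nu$-torsor to a finite subgroup. So if a short exact sequence of modules splits over every finite subgroup, then $\IC$ takes it to a locally split sequence of perverse sheaves. In that case $\mathbf H$ takes it to a long exact sequence of $\Rr_\nu$-modules.

Let $W^{\rm aff}_{\nu'}\subset\widetilde W_{\nu'}$ be the affine Weyl group. Its apartment is equivariantly contractible for every finite subgroup. Inducing the augmented cellular chain complex to $\widetilde W_\nu$ gives an exact sequence
$$0\to E_N\to\dots\to E_0\to R[\widetilde W_\nu/W^{\rm aff}_{\nu'}]\to0$$
which splits over every finite subgroup. In type $A$ all vertex stabilisers are conjugate to $W_{\nu'}$ in $\widetilde W_{\nu'}$, and the stabilisers of the other cells are conjugate to smaller Young subgroups. Thus $E_0$ is a sum of copies of $R[\widetilde W_\nu/W_{\nu'}]$, and the other $E_i$ are sums of such modules for strictly finer compositions. By \eqref{eqn:IC} and induction, our point lies in the support of $\mathbf H(R[\widetilde W_\nu/W^{\rm aff}_{\nu''}])$ for some $\nu''$.

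Using smallness again, this module is $H^*_{\rm cpt}(Y^{\nu''}\cap\Omega,\kappa\otimes R[\tau^\pm])$. The ring $\Rr_\nu$ acts through the finite homomorphism which sends the variables of the $j$-th part to $\tau_j$. Reordering the parts conjugates $W^{\rm aff}_{\nu''}$, and so does not change the module. Lift our point to a point of its support over $R[\tau^\pm]$. For each ordering, the lift lies in the support of the cohomology of some $\Dd$-stratum of $Y^{\nu''}\cap\Omega$. That stratum is non-empty, and it satisfies \eqref{eqn:star} by Lemma \ref{lemma:reglue}, applied to the localisation of $R[\tau^\pm]$.
\end{proof}

For $1\leq k\leq n$ let $\bar k=\lceil k/r\rceil$. We define the homogeneous polynomial
$$\Delta=\prod(q_l-\omega^iq_k)\in\Rr_{\sP},$$
where the product is over all $k,l$ and $i\in\Zb/m$ with $\bar l\not\equiv\bar k+i\pmod m$.

\begin{corollary}\label{cor:support}
Use the standard arc system, and let $\nu'$ refine $\sP$.
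\begin{itemize}
\item[(a)] If $Y\neq Z$ is a stratum of $M^{\sP}$, then $H(\Ll Y^{\nu'})[\Delta^{-1}]=0$.
\item[(b)] The module $H(\Ll Z^{\nu'})$ is supported at points of the form $q_k=\omega^{\bar k}\tau$. In particular, $\Delta$ and $q_1+\dots+q_r$ act invertibly on it.
\item[(c)] Every point in the support of $H(\Ll M^{\sG})$ has an ordering $q$ with $\Delta(q)\neq0$.
\end{itemize}
\end{corollary}
\begin{proof}
In (a), condition \eqref{eqn:star} makes a factor of $\Delta$ vanish.

For (b), let $\omega\tau$ be a value occurring in the first part of $\sP$. Inside the $i$-th part of $\sP$, put the parts of $\nu''$ with value $\omega^i\tau$ first. They define subspaces $V_i'\subset\gr_i$. By \eqref{eqn:star}, each arc $\delta$ carries $V'_i$ into $V'_{i+|\delta|}$. So the $V_i'$ form a non-zero subsystem of the local system $\widetilde V$ from the proof of Lemma \ref{lemma:Z}. Over $\Omega$ this local system is irreducible, and hence $V_i'=\gr_i$. The last assertion holds because $r$ and the elements $1-\omega^i\neq0$ are units in $R$.

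In (c), condition \eqref{eqn:star} for the arc $a$ shows that the multiset $q$ is stable under multiplication by $\omega$. Write it as $(\omega q',\omega^2q',\dots,\omega^mq')$, where the entries of $q'$ are taken from a fixed set of representatives modulo powers of $\omega$. Then $\Delta(q)\neq0$.
\end{proof}

Let $i^*$ denote restriction to $\overline Z$, and $j_!$ extension by zero from $Z$ to $\overline Z$. By the corollary we have isomorphisms
$$H(\Ll M^{\nu'})[\Delta^{-1}]\xrightarrow{\ i^*\ }H(\Ll\overline Z^{\nu'})[\Delta^{-1}]\xleftarrow{\ j_!\ }H(\Ll Z^{\nu'}).$$
They define an $\Rr_{\nu'}$-linear map $\Theta=j_!^{-1}i^*\colon H(\Ll M^{\nu'})\to H(\Ll Z^{\nu'})$. It preserves $d$ and commutes with $\pull$.

\begin{proposition}\label{prop:Theta}
For $\nu'=\sP$, the map $\Theta$ is induced by a map of spectra $\sS(\Ll_dM^{\sP};\xi)\to\sS(\Ll_dZ;\xi)$. The composite $\Theta\circ\pull\colon H(\Ll_dM^{\sG})\to H(\Ll_dZ)$ is split injective.
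\end{proposition}
\begin{proof}
Write $\Delta$ as a polynomial in $\omega$ and the elementary symmetric functions. Construction \ref{con:hecke} then lifts it to an endomorphism of a sheaf of spectra on $\Uu^{\sP}$. Form its mapping telescope. In
$$\sS(\Ll M^{\sP};\xi)\to\sS(\Ll\overline Z;\xi)[\Delta^{-1}]\leftarrow\sS(\Ll Z;\xi)$$
the second map is an equivalence by (S5). This proves the first assertion.

The two modules in the second assertion are finitely generated by Proposition \ref{prop:real}, and $R$ is a Dedekind ring. It therefore suffices to prove injectivity modulo every ideal $\mathfrak a\subset R$. Suppose that $v$ is sent to zero modulo $\mathfrak a$. Then $\Delta^N\pull(v)\in\mathfrak aH(\Ll M^{\sP})$ for some $N$. By \eqref{eqn:trace}, the class of $v$ modulo $\mathfrak a$ is annihilated by all sums $\sum_{w\in S_n/W_{\sP}}w(f\Delta^N)$ with $f\in\Rr_{\sP}$.

Let $q$ be as in Corollary \ref{cor:support}(c). Entries in different parts are distinct, so the stabiliser of $q$ in $S_n$ lies in $W_{\sP}$. Since $\Rr_{\sP}$ separates $W_{\sP}$-orbits, one of these sums is non-zero at $q$. The class of $v$ thus has empty support, and it vanishes.
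\end{proof}

\section{The endoscopic map}\label{sec:map}

\subsection{Main construction}

Only the classes of $d$ and $e$ modulo $n$ matter, so we assume $e\geq d$. We write $\End V$ for the endomorphisms of the fibre at a point of $\partial$, and $\mathfrak l=\bigoplus_i\End(\gr_i)$ for $\nu=\sP$. The presentations by matrices give the stable tangent bundles
$$TM_d=(2g-2)\End V+\Cb^2,\qquad TN_e=(2g-2)\mathfrak l+\Cb^2.$$

\begin{construction}\label{con:main}
Let $\xi=(2g-2)\End V+\Cb^2$; it is defined on all our spaces. Omitting the twists from the notation, let $\mathsf f'$ be the composite
\begin{multline*}
\sS(M_d;\xi)\xrightarrow{\iota_y}\sS(M^{\sG}_{\zeta_d,1})\simeq\sS(M^{\sG}_{\zeta_d,u})\xrightarrow{\iota_{\sG\sP}}\sS(M^{\sP}_{\zeta_d,u})\simeq\sS(\Ll_dM^{\sP})\\
\xrightarrow{\ \Theta\ }\sS(\Ll_dZ)\xrightarrow{\sT_{1,1}^{e-d}}\sS(\Ll_eZ)\simeq\sS(Z_{\zeta_e,u})\simeq\sS(Z_{\zeta_e,1}).
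\end{multline*}
The unnamed equivalences are parallel transport along $[1,u]$ and Proposition \ref{prop:real}. We put
$$\mathsf f=\rho_y\mathsf f'\colon\sS(M_d;\xi)\to\sS(Z_{\zeta_e};\xi+\uu).$$
By Lemma \ref{lemma:Z}, the bundle $\xi+\uu-TZ_{\zeta_e}$ restricts on $N_e$ to $(2g-2)(\End V-\mathfrak l-\uu)$. As a real bundle this is $\Ff=(g-1)(\End V/\mathfrak l)$. By (S4) we have constructed a map
\begin{equation}\label{eqn:f}
\mathsf f\colon\varepsilon\Sigma^\infty_+\widetilde M_d[1/n]\to\Th(N_e,\Ff)\wedge\Sb_R,\qquad \Sb_R=\varepsilon\,\Sb[\mu_m][1/n].
\end{equation}
\end{construction}

On homology, $\mathsf f$ is $R$-linear and commutes with multiplication by classes pulled back from $\Tb$, since every step does. Moreover $\mathsf f'$ is split injective on homology, by \eqref{eqn:retract}, Propositions \ref{prop:real} and \ref{prop:Theta}, and Corollary \ref{cor:support}(b). It remains to find the image. For the rest of this section, homology has complex coefficients unless stated otherwise.

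\subsection{Description by full flags}

Let $T\subset\SL_n$ be the diagonal torus and $T_1$ its maximal compact subgroup. Let $\Cb_s$ be the module on which $\tau_k$ acts by $\omega^{\bar k}$. For a local system on $T$, on $T\times\Cb^\times$ or on a coset of $T_1$, a subscript $s$ denotes the generalised eigenspace of $\pi_1(T)$ which becomes unipotent after tensoring with $\Cb_s$. We write $\pr_s$ for the projection to it. By Proposition \ref{prop:trivial}(b), this applies to $H(M^{\sB}_t)$ and $H(M^{\sB}_{t,u})$.

Fix finitely many arc systems. Over a dense Zariski open set of generic parameters, the cohomology groups of all locally closed unions of strata form local systems. We call these parameters \emph{good}. They include a coset of $T_1$: choose the moduli so that one monomial dominates in an equation vanishing on the complement. Over such a coset, Lemma \ref{lemma:reglue} with $E=\Cb_s$ shows that the strata outside $Z_\Dd$ have no $s$-part. We obtain isomorphisms
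\begin{equation}\label{eqn:s-part}
H(M^{\sB}_t)_s\xrightarrow{\ i^*\ }H((\overline Z_\Dd)^{\sB}_t)_s\xleftarrow{\ j_!\ }H((Z_\Dd)^{\sB}_t)_s,
\end{equation}
and likewise when $y$ is present. We choose the number $u>1$ in Construction \ref{con:main} so that $T\times\{u\}$ contains good parameters for the standard system.

\begin{lemma}\label{lemma:theta}
There is an isomorphism $\theta\colon H(M^{\sB}_t)_s\to H(Z^{\sB}_t)$ of local systems on the generic locus which satisfies $i^*=j_!\theta$ at good parameters. For $v\in H(M_d)$ we have
\begin{equation}\label{eqn:formula}
\iota_{\sP\sB}\,\mathsf f'(v)=\iota_y\,\theta(v'),
\end{equation}
where $v'$ is a sum of parallel transports of $\pr_s\iota_{\sG\sB}(v)$ along paths in $T$ from $\zeta_d$ to $\zeta_e$.
\end{lemma}
\begin{proof}
The space $\Ll_dY^{\sB}$ is the pullback of the family $Y^{\sB}_{t,u}$ to the universal cover $\{\lambda\in\Rb^n:\sum\lambda_k=d\}$ of $T_1$, and the $q_k$ act by translations. By Corollary \ref{cor:support}(b), $H(Z^{\sB}_{t,u})$ equals its $s$-part over $T_1\times\{u\}$. Its composition factors extend to $T\times\Cb^\times$, so the same holds over every coset of generic parameters. It then holds for $H(Z^{\sB}_t)$ as well, because $\iota_y$ is injective.

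By \eqref{eqn:s-part}, the maps $i^*$ on $H(M^{\sB}_t)_s$ and $j_!$ on $H(Z^{\sB}_t)$ are injective with the same image, at one good parameter. The set of good parameters is connected, so this is true at all of them. This defines $\theta$. It extends to the generic locus, since the good locus is Zariski open and dense. In the presence of $y$ we obtain an isomorphism $\theta^+$ in the same way.

Let $t$ be good. Applying $\iota_y$ to $i^*w=j_!\theta w$ gives $i^*\iota_yw=j_!\iota_y\theta w$ at the parameter $(t,1)$. This is an equality between germs of sections of a sheaf, so it also holds at nearby good parameters. Hence $\theta^+\iota_y=\iota_y\theta$.

Next we claim that $\Theta=\theta^+\pr_s$ for full flags. The map $\Theta$ kills the other generalised eigenspaces, being $\Rr_{\sB}$-linear. As $T_1$ is Zariski dense in $T$, its universal cover contains a ball of good parameters. Every class in $H(\Ll_dM^{\sB})$ or $H(\Ll_dZ^{\sB})$ is extended by zero from the family over this ball. There $i^*=j_!\theta^+$ holds on the $s$-part, which proves the claim.

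Finally, $\iota_{\sP\sB}$ corresponds to $\pull$, which commutes with $\Theta$ and with $\sT_{1,1}=q_1+\dots+q_r$. For full flags, each $q_k$ is a parallel transport from $\zeta_d$ to $\zeta_{d+1}$. Combining these facts gives \eqref{eqn:formula}.
\end{proof}

\begin{corollary}\label{cor:split}
The map $\mathsf f$ is split injective on homology with coefficients in $R$, and $\iota_{\sP\sB}\,\mathsf f(v)=\pm n\,\theta(v')$.
\end{corollary}
\begin{proof}
The formula follows from \eqref{eqn:formula} and \eqref{eqn:retract}. Since $\iota_{\sP\sB}$ is injective over $\Cb$, it implies $\iota_y\mathsf f=\pm n\,\mathsf f'$ over $\Cb$. Let $L$ be a left inverse of $\mathsf f'$ over $R$. Then $L\iota_y\mathsf f=\pm n$ over $\Cb$. This also holds over $R$, because $H(M_d)$ is torsion-free (Proposition \ref{prop:torsion}).
\end{proof}

\subsection{Moving the puncture}

Let $\sigma$ be the deck transformation of $\widetilde X$ which takes $\partial_i$ to $\partial_{i+1}$. It acts on $N_e$. Poincar\'e duality and \eqref{eqn:det} identify $H(Z^\nu_z)$ with $H_*(N^\nu_z)$.

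\begin{proposition}\label{prop:eigen}
The image of $\mathsf f$ in $H_*(N_e)$ lies in an eigenspace of $\sigma$. The eigenvalue is a real multiple of $\omega^{d}$ or of $\omega^{-d}$.
\end{proposition}

Close up $a$ to a loop through $x$, and let $\phi$ be the diffeomorphism of $S$ obtained by dragging the disc once around this loop. It acts on the families $M^\nu_z$. It preserves $\det V(b)$, and we lift it to the covers by fixing $\beta$. On homology it commutes with parallel transport, and hence with $\pr_s$. We record its effect in two cases.

On $M_d$ it is the tensor product with a rank one local system whose holonomy along $b$ is $\zeta_d^{\pm1}$. Deform this holonomy to $1$ through $\ex(\pm vd/n)$, $v\in[0,1]$. Along the way $\beta$ is multiplied by $\ex(\pm vd/m)$. Thus $\phi$ acts on $H(M_d)$ by a scalar $\omega^{\pm d}$.

The map $\phi$ lifts to a diffeomorphism $\tilde\phi$ of $\pi^{-1}(S)$ fixing each $\partial_i$. So it preserves $N^\nu_z$; we call the restriction $\phi_N$. It multiplies $\det\widetilde V(\tilde b)$ by a monomial in $t$. By \eqref{eqn:det} the $m$-th power of this monomial is $1$, so the monomial is $1$. Hence $\phi_N$ respects the trivialisation of $\kappa$. On the closed surface $\widetilde X$, the lift $\tilde\phi$ is isotopic to $\sigma^{\pm1}$. On $N_e$, where the boundary monodromies are scalar, $\phi_N$ therefore differs from $\sigma^{\pm1}$ by the tensor product with a fixed rank one local system. The two maps are homotopic.

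We now define tautological classes on $N^{\sB}_t$. A logarithm of $t$ extends the universal bundles $V$ and $\widetilde V$ topologically across the discs. We take the logarithm obtained from $e/n$ along a path of generic parameters from $\zeta_e$ to $t$. Universal bundles are only defined up to twisting, so we normalise their Chern characters by the condition that $c_1$ of the fibre of $V$ at a point vanishes. Let $\mathcal T\subset H^*(N^{\sB}_t)$ be the subring generated by the K\"unneth components of $\operatorname{ch}(\widetilde V)$ and by the Chern classes of the graded lines of the flags. By Markman's theorem \cite{Ma}, the K\"unneth components generate $H^*(N_e)$ (see \cite{HT2} for the comparison of universal bundles). For $t=\zeta_e$, the ring $\mathcal T$ thus surjects onto the cohomology of the flag bundle of $N_e$.

\begin{claim}\label{claim:linear}
The operator $\mathsf R=\phi_N^{-1}\theta\phi\theta^{-1}$ on $H_*(N^{\sB}_t)$ commutes with the action of $\mathcal T$.
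\end{claim}
\begin{proof}
All data are flat in $t$. We may thus take $t$ in a coset of $T_1$ which is good for the finitely many arc systems used below.

Some generators are restricted from $M^{\sB}_t$: the classes at a point, the integral over $\pi^{-1}(a)$, and the integral over $\widetilde X$. The last two are the integrals of $\operatorname{ch}(V)$ over $a$ and over $X$. These classes preserve the $s$-part, because their monodromy in $t$ is unipotent. Indeed, only the integral over $X$ depends on the logarithm, and it changes by classes at a point. The map $\theta$ is linear over such classes and over their images under $\phi$. Hence $\mathsf R$ commutes with them.

Next let $\delta$ be an arc which is disjoint from $a$ and $b$, and whose endpoints alternate with those of $a$ on $\partial$. Such arcs represent the homology classes $b_1$, $b_1+a_j$ and $b_1+b_j$ for $j\geq2$. Their lifts, together with $\pi^{-1}(a)$, span $H_1(\widetilde X,\Cb)$. On the closed subset $Z_{\{\delta\}}$, the flag of type $\sP$ is invariant along $\delta$. Closing up $\delta$ along $\partial$, we obtain classes
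$$\psi_{\delta,i}=\int_\delta\operatorname{ch}(\gr_i),\qquad i\in\Zb/m.$$
For fixed $t$ they do not depend on how $\delta$ is closed up, since the monodromy $h_i$ is homotopic to the identity. They restrict to the remaining generators of $\mathcal T$.

By \eqref{eqn:s-part}, multiplication by $\psi_{\delta,i}$ defines an operator $\Psi_{\delta,i}$ on $H(M^{\sB}_t)_s$. Whenever $\overline Z_\Dd\subset Z_{\{\delta\}}$, the isomorphism \eqref{eqn:s-part} for $\Dd$ turns $\Psi_{\delta,i}$ into multiplication by $\psi_{\delta,i}$. This applies to $\theta$, because $\delta$ is disjoint from $b$. We define $\psi_{\phi(\delta),i}$ and $\Psi_{\phi(\delta),i}=\phi\Psi_{\delta,i}\phi^{-1}$ in the same way.

The arc $\phi(\delta)$ runs along one side of $a$, then along $\delta$, and returns along the other side of $a$. So $\Dd=\{\delta,a,\phi(\delta)\}$ is an arc system, up to isotopy. On $Z_\Dd$, the holonomy along $\delta$ preserves both flags $F^\pm$ attached to $a$. These flags are in cyclic position, so their graded pieces are canonically isomorphic after a shift of the index. Hence $\psi_{\phi(\delta),i}=\psi_{\delta,i\pm1}$ on $Z_\Dd$. This identity restricts to $N^{\sB}_t$, and by \eqref{eqn:s-part} it gives $\Psi_{\phi(\delta),i}=\Psi_{\delta,i\pm1}$. Thus $\theta\phi\theta^{-1}$ and $\phi_N$ both conjugate multiplication by $\psi_{\delta,i}$ into multiplication by $\psi_{\delta,i\pm1}$, with the same sign.
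\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eigen}]
The space $N^{\sB}_t$ is connected \cite{HLRV}. Let $\mu$ be the eigenvalue of $\mathsf R$ on $H_0(N^{\sB}_t)$; it does not depend on $t$. By the claim, $\mathsf R\eta-\mu\eta$ pairs to zero with $\mathcal T$ for every homology class $\eta$.

Take $t=\zeta_e$ and $\eta=\iota_{\sP\sB}\mathsf f(v)=\pm n\,\theta(v')$. Since $\phi v'=\omega^{\pm d}v'$, we have
$$\mathsf R\eta-\mu\eta=\iota_{\sP\sB}\big(\omega^{\pm d}\phi_N^{-1}\mathsf f(v)-\mu\,\mathsf f(v)\big).$$
On homology, $\iota_{\sP\sB}$ is the transfer to the flag bundle of $N_e$, followed by its inclusion in $N^{\sB}_{\zeta_e}$. As $\mathcal T$ surjects onto the cohomology of the flag bundle, the term in brackets vanishes. Since $\phi_N$ acts as $\sigma^{\pm1}$, it remains to show that $\mu$ is real.

The number $\mu$ is the eigenvalue of $\phi$ on the line of highest cohomological degree in $H(M^{\sB}_t)_s$. Choose an orientation-reversing diffeomorphism of $X$ which fixes the loop $a$ pointwise and reverses $b$. It sends $M^{\sB}_t$ to $M^{\sB}_{t^{-1}}$ and $\beta$ to $\beta^{-1}$, and it commutes with $\phi$. It replaces both $\kappa$ and $\Cb_s$ by their complex conjugates. Composed with complex conjugation of the coefficients, it gives an antilinear isomorphism between these lines which commutes with $\phi$. Hence $\mu=\bar\mu$.
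\end{proof}

\section{Proofs of the main results}

\begin{theorem}\label{thm:sector}
In Situation \ref{sit} there is an equivalence of spectra
$$\varepsilon\,\Sigma^\infty_+(\MSL_d)_{hc^\perp}[1/n]\simeq\varepsilon\,\Th(C_c,\Ff_c)_{h\Gamma}[1/n],$$
where $\varepsilon$ acts through $\Gamma/c^\perp$ on the left and through $c^*$ on the right.
\end{theorem}
\begin{proof}
Write $\mathsf X$ for the left-hand side and $\varepsilon\mathsf Y$ for the right-hand side.

\emph{Step 1. Removing the determinant.} We have $\widetilde M_d=(\MSL_d\times\Tb)/c^\perp$. An irreducible local system fixed by $c$ is a direct image $\pi_*\widetilde V$, and choosing $\widetilde V$ amounts to choosing a factor of $\Aa^c=\mathfrak l$. Hence $N_e=(C_c\times\Tb)/\Gamma$. Here $\sigma$ generates $c^*$, and $\Ff$ is induced by $\Ff_c$. The maps
$$\widetilde M_d\to(\MSL_d)_{hc^\perp}\times\Tb,\qquad N_e\to(C_c)_{h\Gamma}\times\Tb,$$
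whose second components are $\det$, are isomorphisms on $\Zb[1/n]$-homology. So \eqref{eqn:f} is a map
$$\mathsf X\wedge\Tb_+\to\mathsf Y\wedge\Sb_R\wedge\Tb_+.$$
Restrict it to $1\in\Tb$ and collapse $\Tb$ in the target. This gives $\check{\mathsf f}\colon\mathsf X\to\mathsf Y\wedge\Sb_R$. The groups $H_*(\mathsf X)$ and $H_*(\mathsf Y)\otimes R$ are the common kernels of the cap products with $H^1(\Tb)$, and $\mathsf f$ commutes with these products. By Corollary \ref{cor:split}, $\check{\mathsf f}$ is split injective on homology. By Proposition \ref{prop:torsion}, both homology groups are torsion-free.

\emph{Step 2. Ranks.} By \cite[Theorem 0.5]{MS} (see also \cite[Theorem 7.24]{GWZ}), any two characters $\chi,\chi'$ of $\Gamma$ with kernel $c^\perp$ satisfy
$$\dim H^i(\MSL_d,\Cb)_\chi=\dim H^{i-2F_c}(\MSL_e^c,\Cb)_{\chi'}.$$
On $C_c$, the function $\det\widetilde V(\tilde b)$ takes $m$ values by \eqref{eqn:det}. The element $\sigma$ multiplies it by $\ex(\pm e/m)$, and $\gamma\in\Gamma$ multiplies it by $\gamma(b)^r$. Thus $C_c/\Gamma=\MSL_e^c/c^\perp$, with $c^*$ corresponding to $\Gamma/c^\perp$. In each degree, the $R$-rank of $H_*(\mathsf X)$ is therefore the multiplicity of any faithful character of $c^*$ in $H_*(\mathsf Y,\Cb)$.

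\emph{Step 3. The image lies in the eigenspace of a faithful character $\chi$ of $c^*$.} We may assume $m>1$. Proposition \ref{prop:eigen} gives a character with $\chi(\sigma)=\pm\omega^{\pm d}$. It is faithful unless $m\equiv2\pmod4$ and the first sign is negative, in which case $\chi$ is a square. We exclude this case by comparing ranks.

The cohomology of $N_e$ is that of $\Jac(\widetilde X)$, tensored with that of the $\PGL_r$ moduli space. By \cite{Ma}, the latter vanishes in degree $1$ and is $\sigma$-invariant in degree $2$. So $H^1(C_c/\Gamma,\Cb)$ contains each non-trivial character $2g-2$ times, and does not contain the trivial one. By Step 2 and injectivity, $\chi\neq1$. A non-trivial character $\chi$ occurs in $H^2(C_c/\Gamma,\Cb)$ as often as in $\Lambda^2H^1$, namely
$$2(m-2)(g-1)^2-(g-1)\,\#\{\psi:\psi^2=\chi\}$$
times. For $m$ even, this number is smaller for a square than for a faithful character. So $\chi$ is not a square, again by Step 2 and injectivity.

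\emph{Step 4. Conclusion.} On homology, $\check{\mathsf f}$ is now a split injection into the torsion-free module $(H_*(\mathsf Y)\otimes R)_\chi$, which has the same rank as the source. It is thus an isomorphism onto this module. Since $R$ is \'etale over $\Zb[1/n]$, the trace $R\to\Zb[1/n]$ maps this eigenspace isomorphically to $\varepsilon H_*(\mathsf Y)$. The spectrum $\Sb_R$ is a wedge of copies of $\Sb[1/n]$, so the trace is induced by a map of spectra. The composite $\mathsf X\to\mathsf Y\wedge\Sb_R\to\mathsf Y\to\varepsilon\mathsf Y$ is a homology isomorphism of bounded below spectra, and hence an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The assignment $c\mapsto c^\perp$ is a bijection from the cyclic subgroups of $\Gamma$ to the kernels of its characters. The idempotents of $\Zb[1/n][\Gamma]$ therefore split $\Sigma^\infty_+\MSL_d[1/n]$ into the left-hand sides of Theorem \ref{thm:sector}. This proves (a). Part (b) follows by taking maps to $E$.

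For $\MSL_d$, part (c) follows from (a) by fixing $e$. For $\MPGL_d$ it is the case $c=1$ of Theorem \ref{thm:sector}. The $\GL_n$ case follows, because $\Sigma^\infty_+M_d[1/n]\simeq\Sigma^\infty_+\MPGL_d[1/n]\wedge\Tb_+$.
\end{proof}

\begin{corollary}
If $n$ is prime, then $\Sigma^\infty_+\MSL_d[1/n]$ is the wedge of $\Sigma^\infty_+\MPGL_d[1/n]$ and finitely many $\Zb[1/n]$-local spheres.
\end{corollary}
\begin{proof}
For $c\neq1$ we have $r=1$, so $N_e$ is a complex torus. The bundle $\Ff$ is trivial, since parallel transport on $\widetilde X$ identifies the lines $\gr_i$. Thus $\Th(N_e,\Ff)$ is a wedge of spheres. After inverting $n$, a retract of it has free homology and surjective Hurewicz map, so it is again a wedge of spheres.
\end{proof}

\begin{rmk}\label{rmk:KU}
The relation between Definition \ref{def:stringy} and twisted $K$-theory is the usual fixpoint decomposition \cite{AS}. It is not used in the proofs, and we recall it briefly. With $n$ inverted, the representation ring of $\Gamma$ is a product indexed by the cyclic subgroups. By the localisation theorem, the factor of $\KU^*(\MPGL_e,\alpha)[1/n]$ indexed by $c$ can be computed on $\MSL_e^c$. There, twisted $\Gamma$-equivariant bundles are the same as twisted $\Gamma/c$-equivariant bundles on $C_c$ \cite[Section 2]{GS}. The factor in question is the $\varepsilon$-part of the corresponding Borel theory, in which the twist disappears once $n$ is inverted. The Thom isomorphism now gives $\KU^*(\MPGL_e,\alpha)[1/n]\simeq\KU[1/n]^*_{\st}(\MPGL_e,\alpha)$.
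\end{rmk}

\section{Vanishing of torsion away from the rank}\label{sec:torsion}

We have only needed torsion-freeness after inverting $n$. We use three statements from \cite{GS}, numbered as in the arXiv version.
\begin{itemize}
\item[(i)] The $\GL_r$-Higgs moduli spaces of coprime degree have torsion-free cohomology (Theorem 6.1).
\item[(ii)] In the completed Grothendieck ring of varieties, $[\MSL_d\times\Jac(X)]$ is a linear combination of Tate twists of classes $[Y(\underline l,\underline k)]$ (Proposition 6.4). Here $Y(\underline l,\underline k)$ is the pullback of multiplication by $n$ along the map $\prod_i\operatorname{Sym}^{l_i}X\to\Jac(X)$ given by the sum of $k_i$ times the Abel--Jacobi maps.
\item[(iii)] The varieties $Y(l,1)$ with a single factor have torsion-free cohomology (Lemma 6.8).
\end{itemize}

\begin{proposition}\label{prop:torsion}
The groups $H_*(N_e,\Zb)$, $H_*(\MSL_d,\Zb[1/n])$ and $H(M_d)$ are torsion-free.
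\end{proposition}
\begin{proof}
The first case is (i). The third follows from the second, since $H(M_d)$ is a summand of $H_*(\MSL_d\times\Tb,\Zb[1/n])$.

For the second, note that $\Gamma\times\prod_iY(l_i,1)$ is a finite cover of $Y(\underline l,\underline k)$ whose degree is a power of $n$. By (iii) and the transfer, $Y(\underline l,\underline k)$ has no $p$-torsion for $p\nmid n$. We finish as in \cite[Section 6.1]{GS}. By (ii), the Gillet--Soul\'e virtual Poincar\'e polynomials of $\MSL_d$ over $\mathbb F_p$ and over $\mathbb Q$ agree. By the Bia\l ynicki-Birula decomposition, each of them is a shifted sum of the Poincar\'e polynomials of the components of the $\Cb^\times$-fixpoint locus. Betti numbers over $\mathbb F_p$ are at least those over $\mathbb Q$, so these components have no $p$-torsion. Frankel's theorem then shows that $\MSL_d$ has none.
\end{proof}

\end{document}
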